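\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}

\begin{document}

\title[Totally real integral points]{On the approximation of measures by totally real integral points in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a compactly supported probability measure on $\R^n$. We prove that $\mu$ is the limit distribution of a bounded generic sequence of Galois orbits of $n$-tuples of totally real algebraic integers if and only if $\int\log|f|\,d\mu\geq0$ for every nonzero integer polynomial $f$. For $n=1$ this is Smith's solution of a problem of Smyth and Serre.

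The main step is an extension of Robinson's theorem on totally real algebraic integers to affine varieties of arbitrary dimension. We lower the dimension by passing to a hypersurface which approximates a positive closed current and almost contains many random real hyperplane sections.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be an integral domain of characteristic zero, generated as a ring by $x_1,\dots,x_N$. Put $X=\Spec(R\otimes\Q)$ and assume that $n=\dim X\geq1$. The main example is the polynomial ring $\Z[x_1,\dots,x_n]$. An \emph{integral point} is a point $\alpha\in X(\overline\Q)$ whose coordinates are algebraic integers. We denote by $O(\alpha)\subset X(\C)$ its Galois orbit and by $\delta_\alpha$ the uniform probability measure on $O(\alpha)$. The point is \emph{totally real} if $O(\alpha)\subset X(\R)$. A sequence of points is \emph{generic} if each nonzero $f\in R$ vanishes at only finitely many of its terms.

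For $f\neq0$, let $\deg f$ be the least $t\geq0$ such that $v(f)\geq t\min\{0,v(x_1),\dots,v(x_N)\}$ for all real valuations $v$ of the fraction field of $R$. For the polynomial ring this is the usual degree. We call a compact set $E$ of smooth points of $X(\R)$ \emph{large} if, for some $c>0$,
\begin{equation}\label{e:large}
\|f\|_E:=\sup_E|f|\geq e^{c\deg f}\quad\text{for all }f\in R\setminus\{0\}.
\end{equation}
Our main result describes the limit distributions of totally real integral points.

\begin{Theorem}\label{T:measure}
Let $E\subset X(\R)$ be a large compact set and let $\mu$ be a probability measure on $E$. The following are equivalent:

(i) $\int\log|f|\,d\mu\geq0$ for every $f\in R\setminus\{0\}$.

(ii) There is a generic sequence of totally real integral points $\alpha_j$ such that $\delta_{\alpha_j}\to\mu$ weakly and each neighborhood of $E$ in $X(\R)$ contains $O(\alpha_j)$ for large $j$.
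\end{Theorem}

A compact subset of $\R$ of capacity $>1$ is large. So is every compact subset of $\R^n$ containing a cube of side $>4$ (see the end of Section \ref{S:proofs}). Thus the theorem applies to every compactly supported probability measure on $\R^n$.

For $R=\Z[x]$, the necessity of (i) was observed by Smyth and Serre. Its sufficiency is due to Smith \cite{Sm}, and was extended to general compact subsets of $\R$ and $\C$ by Orloski and Sardari \cite{OS}. See \cite{BMQS} for applications to heights and \cite{QY} for limit distributions of integral points on curves. In higher dimension, Szachniewicz \cite{Sz}, following the function field work of Ben Yaacov and Hrushovski \cite{BH}, showed that height data compatible with the product formula are approximated by algebraic points. This controls averages over the conjugates. It does not make the points integral or totally real, and it does not keep all the conjugates in a given set.

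Theorem \ref{T:measure} will be deduced from the following existence theorem.

\begin{Theorem}\label{T:Robinson}
Let $E\subset X(\R)$ be a large compact set and let $U$ be a neighborhood of $E$ in $X(\R)$. Then the integral points $\alpha$ with $O(\alpha)\subset U$ are Zariski dense in $X$.
\end{Theorem}

The conclusion for all $U$ implies \eqref{e:large} with $c=0$, since a nonzero algebraic integer has a conjugate of modulus $\geq1$. For the affine line, Theorem \ref{T:Robinson} is Robinson's theorem \cite{Ro}, the real form of the Fekete-Szeg\H{o} theorem. For curves it follows from Rumely's theorem with local rationality conditions \cite{Ru3}, which builds on Cantor's work \cite{Ca} and which we use.

In higher dimension, Moret-Bailly \cite{MB} constructs totally real points provided that no condition is imposed at some place. Chinburg, Moret-Bailly, Pappas and Taylor \cite{CMPT} impose conditions at all places. They assume that a suitable finite morphism to projective space is given, and their points lie in complex neighborhoods. To our knowledge, both theorems above are new for every $n\geq2$.

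The proof is by induction on $n$. It uses the method by which Coman and Marinescu \cite{CM} approximate the currents $c_1(L,h)^k$. One first makes the metric strictly positive, then writes the current as an expectation of zero currents of random sections (cf.\ \cite{SZ}), and finally replaces the expectation by a finite average using the law of large numbers. We apply this to a current which contains a small multiple of the expectation of a random \emph{real} hyperplane. The resulting hypersurface has many real sheets. After a small perturbation it is defined over $\Z$ and its sheets are strongly connected to each other. A function which is small on its real locus then produces a divisor on the ambient variety, and this divisor is ruled out by the arithmetic Hodge index theorem.

Section \ref{S:div} contains the arithmetic inequality. In Section \ref{S:equi} we prove an equidistribution theorem for Sobolev functions on hypersurfaces and construct the real hypersurfaces. Theorems \ref{T:measure} and \ref{T:Robinson} are proved in Section \ref{S:proofs}.

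\section{Arithmetic divisors at infinity}\label{S:div}

We begin with some notation from Arakelov theory. Let $\cY$ be an integral flat projective $\Z$-scheme with smooth generic fiber of dimension $n$, and let $Y=\cY(\C)$. Put $d^c=\frac1{2\pi i}(\partial-\overline\partial)$. An arithmetic divisor is a pair $Z=(\dv Z,g_Z)$, where $g_Z=-\log|1_{\dv Z}|$ for a continuous metric invariant under conjugation. Real coefficients are allowed. We write $Z\geq0$ if $\dv Z\geq0$ and $g_Z\geq0$. One has $c_1(Z)=dd^cg_Z+[\dv Z]$. For a product $\Xi=M_1\cdots M_n$ we write $c_1(\Xi)=c_1(M_1)\wedge\dots\wedge c_1(M_n)$, and
\begin{equation}\label{e:int}
Z\cdot\Xi=(\Xi\,|\dv Z)+\int_Yg_Z\,c_1(\Xi).
\end{equation}

A divisor is \emph{nef} if its curvature and its degrees on all curves are nonnegative. Products of nef divisors are nonnegative on effective cycles. A $\Q$-divisor $M$ is \emph{ample} if its line bundle is ample, its metric is smooth with positive curvature, and $H^0(\cY,kM)$ has a basis of sections of norm $\leq e^{-ck}$, for some $c>0$ and all large divisible $k$. The sum of an ample and a smooth nef $\Q$-divisor is ample \cite{Zh}. The volume is
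$$\vol Z=\limsup_{k\to\infty}\frac{(n+1)!}{k^{n+1}}\log\#\{s\in H^0(\cY,kZ):|s|\leq1\}.$$
We use three theorems.

\smallskip
(a) If $M,M'$ are nef, then $\vol M=M^{n+1}$ and $\vol(M-M')\geq M^{n+1}-(n+1)M^nM'$ \cite[Theorem 2.2]{Y1}.

(b) If $\vol Z>0$, then on birational models one can write $Z=M+F$ with $M$ ample, $F\geq0$ and $\vol M$ arbitrarily close to $\vol Z$ \cite{Che,Y2}.

(c) If $M_0,\dots,M_{n-1}$ are nef with big generic fibers and $\Theta=M_1\cdots M_{n-1}$, then $(Z^2\Theta)(M_0^2\Theta)\leq(ZM_0\Theta)^2$ for smooth $Z$. Indeed, the form $Z^2\Theta$ is $\leq0$ on a hyperplane, by \cite[Theorem 1.3]{YZ}.
\smallskip

From now on $E$ is large and $U$ is a neighborhood of $E$ in $X(\R)$. Let $R'$ be the integral closure of $R$.

\begin{Lemma}\label{L:count}
Inequality \eqref{e:large} holds on $R'$, and $\log\#\{f\in R':\|f\|_E\leq e^m\}\leq Cm^{n+1}$ for $m\geq1$. Moreover, $E$ meets every irreducible component of $X(\C)$.
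\end{Lemma}

\begin{proof}
Choose $h\neq0$ with $hR'\subset R$, apply \eqref{e:large} to $hf^j$ and let $j\to\infty$. The functions to be counted therefore have degree $\leq m/c$. They lie in a lattice of rank $O(m^n)$ whose points are at mutual distance $\geq1$, which gives the bound. The components of $X(\C)$ correspond to the embeddings of the field of constants $K$. If $E$ missed one of them, Minkowski's theorem would give a nonzero $f\in O_K\subset R'$ with $\|f\|_E<1$.
\end{proof}

In the rest of this section $n\geq2$. Let $\cX_0$ be a normal projective modification of the closure of $\Spec R$ in $\mathbb P^N_\Z$, with smooth generic fiber, which leaves $X_{\rm reg}$ unchanged. Fix an open set $\Omega$, invariant under conjugation, with
$$E\subset\Omega\Subset X_{\rm reg}(\C),\qquad\overline\Omega\cap X(\R)\subset\operatorname{int}U.$$
Let $D$ be the pullback of the hyperplane at infinity. We give it a smooth metric such that $g_D\geq0$, $g_D=0$ on $E$, and $g_D>0$ outside $\Omega$. Put $D^+=D+(0,1)$.

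Fix an ample $A$ on $\cX_0$ such that $A-D^+$ is generated by sections of norm $\leq1$. These give finitely many divisors $A_j$, linearly equivalent to $A$, with
\begin{equation}\label{e:Aj}
D^+\leq\min_jA_j\leq CD^+
\end{equation}
for the Green functions and for the multiplicities on every model. Pullbacks are omitted from the notation. Constants $C$ depend only on the data fixed so far.

The next proposition is a form of the orthogonality estimate of \cite{BDPP}, combined with the choice of a metric adapted to the real locus.

\begin{Proposition}\label{P:model}
For every $\varepsilon>0$ there are a normal projective modification $\cY\to\cX_0$, an ample divisor $L_*$ on $\cY$ with curvature $\omega_*$, and a constant $C_*$ with the following properties. The modification is an isomorphism outside $\dv D$. The scheme $\cY$ and the components $D_i$ of $\dv D$ on $\cY$ have smooth generic fibers. For every small $\tau>0$ there is an ample $L_0=L_*+(0,w)$, with $0\leq w\leq C_*$, such that $B=L_0-A$ satisfies
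\begin{gather}
0\leq B\leq CD^+,\qquad D\cdot L_0^n\leq\varepsilon,\qquad c_1(L_0)\geq\omega_*/C_*,\label{e:model}\\
c_1(L_0)^n\leq C_*\tau^{-n}\mathbf 1_{\{d\leq\tau\}}\,\omega_*^n+\nu'.\label{e:density}
\end{gather}
Here $d$ is the distance to $Y(\R)$, the measure $\nu'$ has mass $\leq\varepsilon$, and $C$ is independent of $\varepsilon$ and $\tau$.
\end{Proposition}

\begin{proof}
Let $\mathsf v$ be the supremum of $\vol(A+B_0)$ over all $B_0\geq0$ on $\cX_0$ such that $\dv B_0$ is a multiple of $\dv D$ and $g_{B_0}=0$ on $E$. The complement of $\dv D$ is proper and birational over $\Spec R$, so $-A$ has a nonzero section $\sigma$ on it. Multiplication by $\sigma^m$ sends the sections of $m(A+B_0)$ of norm $\leq1$ to elements $f\in R'$ with $\|f\|_E\leq e^{Cm}$. By Lemma \ref{L:count}, $\mathsf v<\infty$.

Let $\varepsilon'>0$. By (b) we can write $A+B_0=M+F$ with $\vol M>\mathsf v-\varepsilon'$. Put $B_1=B_0-\min(B_0,F)$. Here the minimum of the divisors is defined by the sum of the ideals of $mB_0$ and $mF$, for $m$ large and divisible. Since $-F$ is relatively ample, this sum is the inverse image of an ideal on $\cX_0$ which is trivial outside $\dv D$. Blow up that ideal, take a log resolution of the generic fiber with centers over $\dv D$, and normalize. This gives $\cY$.

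The divisor $A+B_1=\max(A,M)$ has a continuous semipositive metric. It exceeds $A$ and $M$ by effective divisors with disjoint supports, so it has nonnegative degree on every curve. Hence it is nef. There is a relatively ample $G\geq0$ supported on $\bigcup D_i$, with a metric, such that $A+G$ is ample. We may rescale $G$ so that $g_G\leq1$ on $E$. Take a convex combination of $A+B_1$ and $A+G$, with small weight on the latter, and smooth its metric from above by Richberg's theorem. We obtain an ample $L_*\geq A$ with $L_*^{n+1}\geq\mathsf v-2\varepsilon'$ and $g_{L_*-A}\leq\varepsilon'$ on $E$.

Let $h$ be a smooth function comparable to $d^2$. Let $w_t\geq0$ be the largest $\omega_*$-psh function with $w_t\leq h/t$. By \cite[Theorem 3.4]{Be}, $w_t$ is of class $C^{1,1}$ and
$$(\omega_*+dd^cw_t)^n=\mathbf 1_{\{w_t=h/t\}}(\omega_*+dd^ch/t)^n.$$
Now $w_t=0$ on $Y(\R)$, which is nonpluripolar in each component of $Y$. Hence $w_t\leq C_*$. The relative extremal function of a real cube in a polydisc is $O(|\operatorname{Im}z|)$ near the center, so $w_t\leq C_*d$. Thus $d\leq C_*t$ on the contact set, and the density there is at most $C_*t^{-n}$.

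Take $t=\tau/C_*$. Let $w\geq0$ be a smooth approximation of $(1-\kappa)w_t$, obtained by convolution and a partition of unity, where $\kappa>0$ is small and independent of $\tau$. The approximation holds in $C^1$ and in $W^{2,n}$, with an arbitrarily small loss of positivity. This gives \eqref{e:density}, the last inequality in \eqref{e:model}, and $w\leq\varepsilon'$ on $E$.

Since $(0,1)\leq A_j$, the definition of $\mathsf v$ shows that
$$\mathsf v-2\varepsilon'\leq L_0^{n+1}\leq\vol(L_0+xD)\leq(1+2\varepsilon')^{n+1}\mathsf v,\qquad x\geq0.$$
Choose $b$ with $D+bA$ nef. Since $A\leq L_0$, all mixed products of $L_0$, $A$ and $D+bA$ are at most $C$. Applying (a) to $L_0+x(D+bA)$ and $xbA$, we get
$$\vol(L_0+xD)\geq L_0^{n+1}+(n+1)x\,D\cdot L_0^n-Cx^2,\qquad0\leq x\leq1.$$
With $x=\sqrt{\varepsilon'}$ this gives $D\cdot L_0^n\leq C\sqrt{\varepsilon'}\leq\varepsilon$, if $\varepsilon'$ is small.

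Finally, $B\cdot A^n\leq L_0^{n+1}\leq C$. By \eqref{e:int}, this bounds $\int g_B\,c_1(A)^n$ and the multiplicities of $B$ along the divisors of $\cX_0$. Since $\cX_0$ is normal and a multiple of $L_0$ is globally generated, $\dv B\leq C\dv D$ on $\cY$. Then $g_B-Cg_D$ is a $C'c_1(A)$-psh function on $\cX_0(\C)$ whose mean on each component is bounded above. Hence it is bounded above uniformly, and $B\leq CD^+$ after increasing $C$.
\end{proof}

The divisors $D_i$ need not be $\Q$-Cartier, so we use Mumford's numerical pullback \cite{Mu}. By Lipman's resolution of the two-dimensional local rings of $\cY$ \cite{Li}, there are vertical closed sets $\Sigma_3\subset\Sigma_2$, of codimension $\geq3$ and $\geq2$, and a modification $\cY'\to\cY$ as follows. Outside $\Sigma_2$, the scheme $\cY$ is regular and the modification is an isomorphism. The fibers outside $\Sigma_3$ have dimension $\leq1$. Each component of each $\dv A_j$, in particular each $D_i$, extends from $\cY\setminus\Sigma_2$ to an effective $\Q$-Cartier divisor on $\cY'$ of degree zero on the curves in these fibers.

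We compute on $\cY'$ with these extensions. All our products contain $n-1$ factors pulled back from $\cY$, so exceptional divisors contribute nothing.

Give each $D_i$ a smooth metric with Green function $g_i\geq0$. A \emph{divisor at infinity} is an expression
$$Z=\sum a_iD_i+(0,u),\qquad u\in W^{1,2}(Y),\qquad g=g_Z=\sum a_ig_i+u.$$
Products which are linear or quadratic in $Z$, with smooth remaining factors, are defined by continuity in $u$.

Let $P=(\sum e_iD_i,h)$ be a smooth arithmetic divisor with the same support as some $A_j$, and with $e_i>0$, $h\geq1$. Here the list of the $D_i$ is extended by the other components of $A_j$, for which $a_i=0$. We put
$$\langle Z^2/P,\Xi\rangle=\sum\frac{a_i^2}{e_i}\,(\Xi|D_i)+\int_Y\frac{g^2}h\,c_1(\Xi).$$
The following inequality is modeled on the proof of Zariski's lemma and on the ground state transformation.

\begin{Lemma}\label{L:ground}
Let $\Theta$ be a product of $n-1$ smooth nef divisors on $\cY$, and let $\theta=c_1(\Theta)$, $\varphi=g/h$. Then
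$$Z^2\Theta+\int_Yh^2\,d\varphi\wedge d^c\varphi\wedge\theta\leq\langle Z^2/P,P\Theta\rangle.$$
\end{Lemma}

\begin{proof}
We may assume that $u$ is smooth. Put $\varphi_i=a_i/e_i$. The divisor $\varphi_iP-Z$ does not contain $D_i$. Applying \eqref{e:int} on $\cY$ and then on each $D_i$, we find
$$\langle Z^2/P,P\Theta\rangle-Z^2\Theta=\sum_{i<j}e_ie_j(\varphi_i-\varphi_j)^2(\Theta|D_i\cdot D_j)+J(\theta),$$
where
$$J(\theta)=\sum a_i\int_{D_i}(\varphi_ih-g)\,\theta+\int_Yg\big(\varphi\,c_1(P)-c_1(Z)\big)\wedge\theta.$$
The first sum is nonnegative, so it suffices to prove $J(\theta)\geq\int h^2d\varphi\wedge d^c\varphi\wedge\theta$.

By Tian's theorem \cite{Ti}, $\theta$ is a uniform limit of multiples of products of Fubini-Study forms. Each such product is the expectation of the common zero current of random sections, as in \cite{CM,SZ}. So we may assume that $\theta$ is integration over a smooth curve which meets $\bigcup D_i$ transversally. Away from the intersection points, the last integrand in $J$ equals
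$$\varphi\,d(g\,d^ch-h\,d^cg)=-\varphi\,d(h^2d^c\varphi).$$
Remove small discs around these points and apply Stokes' formula. At a point of $D_i$ the boundary term tends to $-a_i(\varphi_ih-g)$. These terms cancel the sum in $J$, and $\int h^2d\varphi\wedge d^c\varphi$ remains.
\end{proof}

\begin{Proposition}\label{P:key}
Let $\varepsilon$ in Proposition \ref{P:model} be small enough and put $L=L_0+\frac1nA$. Let $Z\geq0$ be a divisor at infinity with
$$Z\cdot L_0^n=1,\qquad Z\cdot B\cdot L^{n-1}\geq-1,\qquad Z^2\cdot L^{n-1}\geq-1.$$
Then, with $c_*>0$ independent of $\tau$ and $Z$,
$$\tau^{-n}\int_{\Omega\cap\{d\leq\tau\}}\min(g,1)\,\omega_*^n\geq c_*.$$
\end{Proposition}

\begin{proof}
Put $p_l=ZA^lL_0^{n-l}\geq0$, $\Theta_l=A^lL_0^{n-1-l}$ and $q_l=Z^2\Theta_l$. The numbers $c_l=\binom{n-1}ln^{-l}$, $0\leq l\leq n$, are strictly decreasing, and
$$-1\leq ZBL^{n-1}=p_0-\sum_{l=1}^n(c_{l-1}-c_l)p_l.$$
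Hence $p_l\leq C$. By (c), $q_l\leq p_{l+1}^2/A^{n+1}\leq C$. Since $\sum c_lq_l\geq-1$, we also have $q_l\geq-C$.

Fix $j$ and let $N_l=\langle Z^2/A_j,A^lL_0^{n-l}\rangle$. We claim that $N_0\leq C$. By \eqref{e:model}, $B\leq(t-1)A_j$ for some $t\leq C$. The divisor $P=(2t-1)A_j-B$ is linearly equivalent to $2tA-L_0$ and satisfies $tA_j\leq P\leq2tA_j$. Lemma \ref{L:ground} gives
$$-C\leq q_l\leq2t\langle Z^2/P,A\Theta_l\rangle-\langle Z^2/P,L_0\Theta_l\rangle\leq2N_{l+1}-\frac{N_l}{2t}.$$
So it is enough to bound $N_n$.

Let $\omega_A=c_1(A)$. Fix a finite union $W$ of balls, invariant under conjugation, which meets each component of $\cX_0(\C)$ and whose closure avoids $\dv A_j$. Solving a Poisson equation on $\cX_0(\C)$, we find a smooth $\phi\geq0$ with $(\omega_A+dd^c\phi)\wedge\omega_A^{n-1}\leq-\omega_A^n$ outside $W$. Apply Lemma \ref{L:ground} with $P=A_j+(0,\phi)$ and $\Theta=A^{n-1}$. The $D_i$ which are exceptional over $\cX_0$ contribute nothing, and for the others $a_i\leq Cp_n$. Hence
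$$\int_Yh^2d\varphi\wedge d^c\varphi\wedge\omega_A^{n-1}+\int_Y\frac{g^2}h\,\omega_A^n\leq C+C\int_W\varphi^2\,\omega_A^n.$$
We have $\int_W\varphi\,\omega_A^n\leq p_n\leq C$. For every $\kappa>0$, the inequality $\|\varphi\|_2^2\leq\kappa\|d\varphi\|_2^2+C_\kappa\|\varphi\|_1^2$ holds on $W$. So the last term can be absorbed, $N_n\leq C$, and the claim follows.

Let $\nu=c_1(L_0)^n$. By \eqref{e:Aj} we now have $\langle Z^2/D^+,L_0^n\rangle\leq C$. Since $D\cdot L_0^n\leq\varepsilon$, and $g_D+1\leq Cg_D$ outside $\Omega$, the Cauchy-Schwarz inequality gives
$$\sum a_i(L_0^n|D_i)+\int_{Y\setminus\Omega}g\,d\nu\leq C\sqrt\varepsilon.$$
Thus $\int_\Omega g\,d\nu\geq\frac12$, while $\int_\Omega g^2d\nu\leq C$. Splitting the first integral at $g=1$ and using Cauchy-Schwarz again, we obtain $\int_\Omega\min(g,1)\,d\nu\geq1/C$. For small $\varepsilon$ the result follows from \eqref{e:density}.
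\end{proof}

\section{Equidistribution for transversal sections}\label{S:equi}

This section is analytic. We work in the following setting.

\smallskip
(A) $Y$ is a projective manifold of dimension $n\geq2$ and $L$ is a Hermitian line bundle with smooth curvature $\omega>0$, both defined over $\R$. The function $\psi$ is Lipschitz on $Y$ and smooth outside $Y(\R)$, and $T=\omega+dd^c\psi\geq\omega/2$.

(B) The sections $s_k\in H^0(Y,L^k)$ satisfy, uniformly on $Y$,
$$|s_k|\leq e^{k\psi+o(k)},\qquad|s_k|+|\nabla s_k|\geq e^{k\psi-o(k)}.$$

Condition (B) is a weak form of Donaldson's quantitative transversality \cite{Do}. Note that $T$ has no mass on $Y(\R)$, because $\psi$ is Lipschitz and $Y(\R)$ has codimension $\geq2$. Let $V_k=\{s_k=0\}$. For a real function $f$ on $V_k$ put
$$\|f\|_k^2=\frac1k\int_{V_k}f^2\omega^{n-1},\qquad\cD_k(f)=\frac1k\int_{V_k}df\wedge d^cf\wedge\omega^{n-2}.$$
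We say that $f_k\to f$ \emph{strongly} if for every $\kappa>0$ there is a continuous $\phi$ on $Y$ with
$$\int_Y|f-\phi|\,T\wedge\omega^{n-1}<\kappa,\qquad\limsup\frac1k\int_{V_k}|f_k-\phi|\,\omega^{n-1}<\kappa.$$

\begin{Theorem}\label{T:mix}
Assume (A) and (B). Then $\frac1k[V_k]\to T$ and $\frac1k\log|s_k|\to\psi$ in $L^1$. Moreover:

(i) There is a constant $C$ such that, for large $k$, $\|f\|_k^2\leq C\cD_k(f)$ whenever $f$ has mean zero on the part of $V_k$ in each component of $Y$.

(ii) If $\|f_k\|_k$ and $\cD_k(f_k)$ are bounded, then a subsequence converges strongly to some $f\in W^{1,2}(Y)$, and along it
$$\int_Ydf\wedge d^cf\wedge T\wedge\omega^{n-2}\leq\liminf\cD_k(f_k).$$
\end{Theorem}

For random sections, lower bounds on the spectral gap by a negative power of the degree were obtained in \cite{AG}.

\begin{proof}
\emph{Step 1.} We smooth the current $[V_k]$. Choose smooth functions $\psi_k\to\psi$, equal to $\psi$ outside shrinking neighborhoods of $Y(\R)$, with $T_k=\omega+dd^c\psi_k\geq\omega/4$. We let them converge so slowly that their derivatives of order $\leq6$ are $O(k)$.

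By (B) and the Cauchy estimates, there is $\Lambda=e^{o(k)}\geq k$ with the following property, in the metric weighted by $e^{-k\psi_k}$. The derivatives of $s_k$ of order $\leq5$ are at most $\Lambda$, and its $1$-jet has norm at least $1/\Lambda$. Choose $r$ with $\log r=o(k)$ and $r\Lambda^j\to0$ for every $j$. Let $\chi$ be smooth and convex, constant for $t\leq-1$ and equal to $t$ for $t\geq0$. Put $\ell=\log|s_k|-k\psi_k-\log r$ and
$$\theta_k=T_k+\tfrac1kdd^c\chi(\ell)=(1-\chi'(\ell))\,T_k+\tfrac1k\chi''(\ell)\,d\ell\wedge d^c\ell.$$
This form is closed and semipositive, and its potential $\psi_k+\chi(\ell)/k$ tends uniformly to $\psi$. It is supported within distance $r\Lambda^{O(1)}$ of $V_k$.

On this tube the nearest point projection $p$ onto $V_k$ has derivatives of order $\leq3$ bounded by $\Lambda^{O(1)}$. If $\zeta$ is the coordinate on a normal disc, then $\ell-\log|\zeta|$ is constant on the disc and $2\zeta\,\partial\ell=d\zeta$, both up to $r\Lambda^{O(1)}$. We have $\int\chi''=\int2(1-\chi')\chi''=1$. Let $F=f\circ p$, $m_k=\theta_k\wedge\omega^{n-1}$, and $dd^cf\wedge\omega^{n-2}=(\Delta f)\,\omega^{n-1}$ on $V_k$. Integration over the normal discs gives, for each fixed smooth form $\alpha$,
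\begin{align}
\int_YF\theta_k\wedge\alpha&=\frac1k\int_{V_k}f\alpha+O(\sqrt r\,\|f\|_k),\label{e:t1}\\
\int_YF^2\theta_k^2\wedge\omega^{n-2}&=\frac1k\int_{V_k}f^2\,T_k\wedge\omega^{n-2}+O(\sqrt r\,\|f\|_k^2),\label{e:t2}\\
dd^cF\wedge\theta_k\wedge\omega^{n-2}&=(\Delta f\circ p+e)\,m_k,\label{e:t3}
\end{align}
where $\|e\|_{L^2(m_k)}\leq\sqrt r\,(\|f\|_k+\|\Delta f\|_k)$. For \eqref{e:t3} we used that the $W^{2,2}$ norm of $f$ is at most $\Lambda^{O(1)}(\|f\|_k+\|\Delta f\|_k)$, by Bochner's formula. Likewise $\|F\|_{L^2(m_k)}=(1+o(1))\|f\|_k$.

With $f=1$, \eqref{e:t1} gives $\frac1k[V_k]\to T$. Every limit of $\frac1k\log|s_k|$ therefore differs from $\psi$ by a locally constant function. This function is zero by (B) and Hartogs' lemma.

\emph{Step 2.} We prove (i). A real $(1,1)$-form $S$ with $L^2$ coefficients can be written $S=c\omega+dd^cv+\pi$, with $c$ locally constant and $\pi$ pointwise primitive. If $dd^cS\wedge\omega^{n-2}\in L^2$, then Stokes' formula gives, with $c_n>0$,
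\begin{equation}\label{e:HI}
-c_n\|\pi\|^2=\int S^2\wedge\omega^{n-2}-2\int v\,dd^cS\wedge\omega^{n-2}-\int c^2\omega^n.
\end{equation}
Here $-v$ is the potential of $S\wedge\omega^{n-1}$ for a Green kernel $G\geq0$ of $(Y,\omega)$.

The functions $\int G(\cdot,y)\,dm_k(y)$ converge uniformly to a continuous function, since the potentials of $\theta_k$ do. By Schur's test, $G$ is uniformly bounded on $L^2(m_k)$. By Dini's theorem and the same test, the norm of $(G-M)_+$ on $L^2(m_k)$ tends to $0$ when $k\to\infty$ and then $M\to\infty$.

Let $f$ be an eigenfunction with $-\Delta f=\lambda f$, $\lambda\leq1$, $\|f\|_k=1$, and with zero means as in (i). Apply \eqref{e:HI} to $S=F\theta_k$. By \eqref{e:t1}--\eqref{e:t3}, we obtain $0\geq\frac14-C\lambda-o(1)$. This proves (i).

\emph{Step 3.} We prove (ii). Suppose first that the $f_k$ are supported in a fixed compact subset of $Y\setminus Y(\R)$ and that $\|\Delta f_k\|_k$ is bounded. Passing to a subsequence, $S_k=F_k\theta_k$ converges weakly to a form $S$. Both $S$ and $dd^cS\wedge\omega^{n-2}$ are in $L^2$.

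The last two terms in \eqref{e:HI} for $S_k$ converge to those for $S$. For the middle term this follows by splitting $G$ into the continuous kernel $\min(G,M)$ and $(G-M)_+$. Since $\|\pi\|$ is weakly lower semicontinuous, \eqref{e:t2} gives
$$\limsup\frac1k\int_{V_k}f_k^2\,T\wedge\omega^{n-2}\leq\int S^2\wedge\omega^{n-2}.$$
Define $f$ by $S\wedge T\wedge\omega^{n-2}=f\,T^2\wedge\omega^{n-2}$. Alexandrov's inequality for mixed discriminants gives $S^2\wedge\omega^{n-2}\leq f^2T^2\wedge\omega^{n-2}$. Expanding the square, we conclude that for continuous $\phi$,
$$\limsup\frac1k\int_{V_k}(f_k-\phi)^2\,T\wedge\omega^{n-2}\leq\int(f-\phi)^2\,T^2\wedge\omega^{n-2}.$$
Hence $f_k\to f$ strongly.

In general, project $f_k$ onto the eigenspaces with eigenvalues $\leq M$. This changes $f_k$ by $O(M^{-1/2})$ in norm. Then multiply by a fixed cutoff function vanishing near $Y(\R)$. The Laplacians remain bounded, and the $L^1$ error is small because $T$ has no mass on $Y(\R)$. A diagonal argument gives strong convergence.

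Finally, let $\beta$ be a smooth real $1$-form supported in $Y\setminus Y(\R)$. Expand $\int_{V_k}|df_k-\beta|^2\geq0$, integrate the cross term by parts, and pass to the limit. Taking the supremum over $\beta$ gives the energy inequality on $Y\setminus Y(\R)$. A submanifold of codimension $\geq2$ is removable for $W^{1,2}$, so $f\in W^{1,2}(Y)$.
\end{proof}

We now construct sections with many real zeros. Fix a real embedding $Y\subset\mathbb P^{N'}$, with Fubini-Study form $\omega_{FS}$. If $a$ is uniformly distributed on a real sphere of suitable radius, then
$$\psi_0(z):=\mathbb E\log\frac{|a\cdot z|}{|z|}=\frac12\log\Big(1+\frac{2\,|\operatorname{Re}z\wedge\operatorname{Im}z|}{|z|^2}\Big)\geq0.$$
To see this, normalize $z$ so that $\operatorname{Re}z\perp\operatorname{Im}z$, and use that the mean of $\log|x\cos t+iy\sin t|$ is $\log\frac{x+y}2$ for $x,y\geq0$. The function $\psi_0$ is essentially Lundin's extremal function. It is Lipschitz and $\omega_{FS}$-psh, and it is smooth off the real locus.

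\begin{Proposition}\label{P:real}
Let $K\subset Y(\R)$ be compact, let $\Omega'$ be an open neighborhood of $K$ in $Y$, and fix a K\"ahler form $\omega_*$. Let $K_\tau$ be the $\tau$-neighborhood of $K$. There are constants $C',\tau_0$, depending only on these data and the embedding, with the following property.

Let $(L,\omega)$ be as in (A), let $\eta>0$ be rational with $\omega\geq2\eta\,\omega_{FS}$, and put $\psi=\eta\psi_0$. For each $\tau<\tau_0$ there is a sequence of real sections $s_k^0$ of $L^k$, with $k\to\infty$ through the multiples of any given integer, such that any real sections $s_k$ with $|s_k-s_k^0|\leq e^{-ck}$, $c>0$, satisfy for large $k$:

(i) Condition (B) holds, and $V_k$ is transversal to finitely many complex submanifolds defined over $\R$ and given in advance.

(ii) $V_k(\R)\cap\Omega'$ meets each component of $Y$ which meets $K$.

(iii) Let $g_k\geq0$ be locally Lipschitz psh functions on $V_k\cap\Omega'$ which vanish at the real points. If $g_k\to g$ strongly on compact subsets of $\Omega'$, along a subsequence, then
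$$\tau^{-n}\int_{K_\tau}\min(g,1)\,\omega_*^n\leq C'\Big(\frac\tau\eta\int_{\Omega'}g\,T\wedge\omega_*^{n-1}\Big)^{1/2}.$$
\end{Proposition}

\begin{proof}
We fix $\delta>0$ and carry out the construction for all large divisible $k$. A diagonal choice with $\delta\to0$ then gives the sequence, and errors of size $e^{-ck}$ become negligible.

\emph{Step 1.} We define the sections. Let $m=\eta k$ and let $a_1,\dots,a_m$ be independent copies of $a$. Let $\sigma$ be a standard real Gaussian section of the positive bundle $L^k\otimes\mathcal O(-m)$. Let $t$ be a standard real Gaussian section of $L^k$, for a fixed smooth positively curved weight within $\delta/100$ of $\psi$. Put
$$\Pi=\sigma\prod_{j=1}^m(a_j\cdot z),\qquad s_k^0=\Pi+\lambda t,\qquad\lambda=e^{-\delta k}.$$
By the law of large numbers, $\frac1m\sum\log(|a_j\cdot z|/|z|)\to\psi_0$ in $L^1$. Gaussian sections are bounded by a power of $k$ with probability tending to $1$. So Hartogs' lemma shows that $|\Pi|$ and $|t|$ are at most $e^{k(\psi+\delta/50)}$ with probability tending to $1$.

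Measure sizes relative to $e^{k\psi}$. The derivatives of $s_k^0$ of order $\leq2$ are then at most $\lambda^{-1}$. By H\"ormander's estimates, any $1$-jet of norm $1$ at a point is attained by a section of norm $k^{O(1)}$ for the smooth weight. Hence, given $\Pi$, the $1$-jet of $s_k^0$ at a real point is a Gaussian vector in $\R^{n+1}$ with covariance $\geq\lambda^4$.

Cover $Y(\R)$ by $O(\varrho^{-n})$ balls of radius $\varrho$. Outside the exceptional event above, the probability that the jet has norm $<\varrho$ somewhere on $Y(\R)$ is $O(\varrho^{-n}(\varrho\lambda^{-3})^{n+1})$. This tends to $0$ for $\varrho=\lambda^{3n+4}$. The jet then has norm $\geq\varrho/2$ within distance $\varrho\lambda^2$ of $Y(\R)$.

At a point $x$ farther away, the jets at $x$ and $\overline x$ can be prescribed independently at a cost $\lambda^{-O(1)}$. So the jet at $x$ is a Gaussian vector in $\R^{2n+2}$ with covariance $\geq\lambda^{O(1)}$. The same covering argument, now in real dimension $2n$, gives $|s_k^0|+|\nabla s_k^0|\geq\lambda^{O(1)}e^{k\psi}$ on $Y$, with an exponent depending only on $n$. It also applies on each of the given submanifolds. This proves (i).

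\emph{Step 2.} We locate real sheets of $V_k$. Let $y\in K$ and let $v$ be a real unit tangent vector at $y$. Since $n\geq2$, there is a real hyperplane through $y$, transversal to $Y$ at $y$ and tangent to $v$. In suitable holomorphic coordinates $(\zeta,w)\in\C\times\C^{n-1}$ near $y$, compatible with conjugation, the nearby hyperplanes cut out graphs $\zeta=h_a(w)$. Here $a$ runs over a small ball $\mathcal A$. Put
$$Q=\{w:|\operatorname{Re}w_i|<r_0,\ |\operatorname{Im}w_i|<C'\tau\text{ for all }i\}.$$
Let $\nu$ be the image, under $(a,w)\mapsto(h_a(w),w)$, of the product of the law of $a$ restricted to $\mathcal A$ and the normalized Lebesgue measure on $Q$.

The map $a\mapsto(h_a(0),\partial_vh_a(0))$ is a submersion. Hence $\nu$ has density $\geq\tau^{-n}/C'$ at the points of $K_\tau$ near $y$ whose imaginary part has direction near $v$. By compactness, finitely many such measures dominate $\tau^{-n}\omega_*^n/C'$ on $K_\tau$. So for (iii) it suffices to estimate $\int\min(g,1)\,d\nu$.

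For $a_j\in\mathcal A$, let $v_j(w)$ be the value of $\frac1k\log|\Pi/(a_j\cdot z)|-\psi$ at $(h_{a_j}(w),w)$. For $w\in Q$, let $\gamma_w$ be the path from $w$ to $\operatorname{Re}w$ which shrinks the imaginary parts of the coordinates one after another. Call the pair $(j,w)$ \emph{good} if $v_j\geq-\delta/10$ on $\gamma_w$.

We claim that the proportion of good pairs tends to $1$ in probability. Conditionally on $a_j$, we have $v_j(w)\to0$ in probability, uniformly in $a_j$ and $w$. This follows from Chebyshev's inequality for the independent linear factors and from the polynomial bounds on the Bergman function for $\sigma$. On a complex coordinate line, $v_j$ becomes subharmonic after adding a function from a fixed family of Lipschitz subharmonic functions, and it is bounded above. So on each such line $v_j\to0$ in $L^1_{loc}$, in probability. For subharmonic functions this implies convergence in $W^{1,1}_{loc}$, and hence uniform convergence on most vertical segments. Fubini's theorem proves the claim.

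Let $(j,w)$ be good and let $w'\in\gamma_w$. Consider the disc $|\zeta-h_{a_j}(w')|\leq3\sqrt\lambda$ over $w'$. By the Cauchy estimates, $|\Pi/(a_j\cdot z)|\geq e^{k(\psi-\delta/5)}$ on this disc. By Rouch\'e's theorem, $s_k$ has exactly one zero in the concentric disc of radius $\sqrt\lambda$. These smaller discs are disjoint for different $j$. The zero depends holomorphically on $w'$, and by uniqueness it is real when $w'$ is real. Thus $\gamma_w$ lifts to a path in $V_k$ which ends at a real point. This proves (ii).

\emph{Step 3.} We prove (iii). Give each index $j$ the weight $1/m$ and give $Q$ its normalized measure. Let $\nu_k$ be the resulting measure on the initial points of the lifted paths. Then $\nu_k\to\nu$ weakly, and $\nu_k\leq C_{\tau,\eta}\frac1k[V_k]\wedge\omega^{n-1}$. Strong convergence therefore gives
$$\int\min(g_k,1)\,d\nu_k\longrightarrow\int\min(g,1)\,d\nu.$$

Put $H=\log(1+g_k)$ and $\Phi=g_k-H$. Then $\min(g_k,1)\leq2H$, $0\leq\Phi\leq g_k$, and $dd^c\Phi\geq dH\wedge d^cH$. Since $H=0$ at the end of each lifted path, its initial value is at most the integral of $|dH|$ along the path.

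Consider the $i$-th segments of these paths. The coordinates $w_l$, $l\neq i$, are constant on them. Each is distributed according to normalized Lebesgue measure on an interval or on a thin rectangle. This measure equals $dd^c\rho_l(w_l)$ for a continuous subharmonic function $\rho_l$ which is locally bounded uniformly in $\tau$. When these coordinates are fixed, the segments cover an area $O(m\tau)$ in the variable $w_i$, counted over all sheets. The Cauchy-Schwarz inequality gives
$$\int H\,d\nu_k\leq C'\sum_i\Big(\frac\tau m\int_{V_k\cap W}dd^c\Phi\wedge\bigwedge_{l\neq i}dd^c\rho_l\Big)^{1/2},$$
where $W\Subset W'\Subset\Omega'$ are fixed coordinate balls.

By the Chern-Levine-Nirenberg argument, the last integral is at most $C'\int_{V_k\cap W'}\Phi\,\omega_*^{n-1}$, with $C'$ independent of $V_k$. Indeed, one modifies each $\rho_l$ outside $W$ so that it equals a fixed smooth psh function near the boundary of an intermediate ball, replaces $\rho_l$ by that function using Stokes' formula, and integrates by parts against a cutoff. Since $m=\eta k$ and $\Phi\leq g_k$, (iii) follows on letting $k\to\infty$.
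\end{proof}

\section{Proofs of Theorems \ref{T:measure} and \ref{T:Robinson}}\label{S:proofs}

We need a Bertini lemma in which the section is prescribed at the archimedean place. Related statements are proved in \cite{Cha}, and the sieve below is of the kind used in \cite{Po}. We keep the notation of Section \ref{S:div}.

\begin{Lemma}\label{L:Bertini}
Let $n\geq2$ and let $L$ be ample on $\cY$. There is $c>0$ with the following property. If $s^0$ is a real section of $L^k$ of norm $e^{O(k)}$, with $k$ large and divisible, then there is $s\in H^0(\cY,L^k)$ with $|s-s^0|\leq e^{-ck}$ such that:

(i) $s$ does not vanish identically on any component of $\Sigma_2$, $\Sigma_3$, $D_i\cap D_j$ $(i\neq j)$, or of a closed fiber of $\cY$ or of a horizontal $D_i$.

(ii) The divisor of $s$ on each vertical $D_i$ is irreducible and generically reduced.

(iii) If $n=2$, the divisor of $s$ on the generic fiber of each horizontal $D_i$ is a single closed point.
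\end{Lemma}

\begin{proof}
We may assume that $L$ is very ample. Let $F$ run over $\cY$ and the horizontal $D_i$. Let $\Gamma_F$ be the closure of a zero-dimensional linear section of the generic fiber of $F$. Choose a finite set $S$ of primes containing $2$ and the primes below $\Sigma_2$, the vertical $D_i$, and the vertical components of the $D_i\cap D_j$. Enlarge it so that $\Gamma_F$ meets every component of $F_p$ for $p\notin S$. If $n=2$, add for each horizontal $D_i$ a new prime $p_i$ of good reduction which splits completely in its field of constants, and choose a component $C_i$ of its fiber over $p_i$.

Fix finitely many closed points over $S$ which meet all components of $\Sigma_2$, $\Sigma_3$, $D_i\cap D_j$, $\Gamma_F$ and $F_p$, $p\in S$. We prescribe $s$ modulo $q=\prod_{p\in S}p$ so that it is nonzero at these points and has the following two properties.

First, (ii) holds. Irreducibility holds on a set of sections of density one, by the Bertini irreducibility theorem over finite fields for varieties of dimension $\geq2$ \cite{CP}. Reducedness follows by prescribing a $1$-jet at one smooth point, which is a condition of positive density.

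Second, if $n=2$, the divisor of $s$ on $C_i$ is a single reduced closed point. This is possible because, by Chebotarev's theorem, every divisor class of large degree on a smooth geometrically irreducible projective curve over a finite field contains a prime divisor. Specialization then gives (iii).

Let $e_1,\dots,e_b$ be a basis of $H^0(\cY,L^k)$ with norms $\leq e^{-3ck}$. Choose $s^1$ in the prescribed class with $|s^1-s^0|\leq qbe^{-3ck}$. Let $s=s^1+q\sum m_je_j$, where the $m_j$ are independent and uniform in $\{1,\dots,M\}$, with $M=\lfloor e^{ck}\rfloor$.

For $p\notin S$, the fiber $F_p$ has a bounded number of components. Vanishing on one of them imposes at least $k$ independent linear conditions modulo $p$, so it has probability at most $(1/p+1/M)^k$. It also forces $s$ to vanish at a point of $\Gamma_F$ over $p$. By \eqref{e:int} on $\Gamma_F$, this can happen only if $p\leq e^{O(k)}$. Since
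$$\sum_{3\leq p\leq e^{O(k)}}(1/p+1/M)^k\longrightarrow0,$$
some choice of the $m_j$ satisfies (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Robinson}]
The proof has four steps.

\emph{Step 1.} We treat the case $n=1$. Regard the smooth projective model of $X$ as a curve over its field of constants $K$, and let $\mathfrak X$ be the set of poles of the $x_j$. Enlarge $E$ to a finite union of compact arcs in $U$. By Lemma \ref{L:count}, all archimedean places $v$ of $K$ are real and the corresponding parts $E_v$ of $E$ are nonempty. For finite $v$ let $E_v=\{\max_j|x_j|_v\leq1\}$. This affinoid is nonempty. Otherwise $R'$ would contain all elements of $K$ which are integral outside $v$, contradicting \eqref{e:large}. For almost all $v$, it is the complement of the residue discs of the points of $\mathfrak X$.

Let $\Gamma$ be the Green matrix of $\prod E_v$ with respect to $\mathfrak X$. It is symmetric and its off-diagonal entries are nonnegative. The Cantor capacity is $>1$ if and only if $\Gamma$ is negative definite \cite{Ru1}. In that case there are infinitely many algebraic points whose conjugates lie in $E_v$ for every $v$, by the main theorem of \cite{Ru3}. So it suffices to show that $\Gamma$ is negative definite.

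Let $s$ be a Galois invariant vector of positive integers, viewed as a divisor on $\mathfrak X$ of degree $|s|$. Its sectional capacity is $\exp(-s^t\Gamma s)$ by \cite{Ru2}. By the definition of sectional capacity and Minkowski's theorem, the number of $f\in R'$ with poles bounded by $ms$ and $\|f\|_E\leq e^{\kappa m}$ is at least
$$\exp\big(m^2(\tfrac12s^t\Gamma s+\kappa|s|+o(1))\big).$$
Lemma \ref{L:count} gives $\frac12s^t\Gamma s+\kappa|s|\leq C\kappa^2$ for all $\kappa>0$. Hence $s^t\Gamma s\leq-|s|^2/(2C)$. This extends by continuity to all nonnegative invariant vectors. By the Perron-Frobenius theorem, the largest eigenvalue of $\Gamma$ has such an eigenvector, so it is negative.

\emph{Step 2.} Let $n\geq2$ and assume the theorem in dimension $n-1$. We construct the hypersurfaces. Fix $\varepsilon$ as in Proposition \ref{P:key}, and with it $\cY$. From now on, $C_*$ denotes constants which may depend on $\cY$ but not on $\eta$, $\tau$ or $k$. We shall choose $\eta$ small in terms of these constants, and then $\tau$ small in terms of $\eta$.

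Let $L=L_0+\frac1nA$ and $\omega=c_1(L)$. By Proposition \ref{P:model}, the forms $\omega_*$, $\omega_{FS}$, $\pm c_1(D_i)$ and $\pm c_1(B)$ are at most $C_*\omega$, and $\omega\leq C_*c_1(L_0)$. Choose a compact neighborhood $K$ of $\overline\Omega\cap X(\R)$ in $X(\R)$ and an open set $\Omega'$ with
$$K\subset\Omega'\Subset X_{\rm reg}(\C),\qquad\overline{\Omega'}\cap X(\R)\subset U.$$
Apply Proposition \ref{P:real}, with the horizontal $D_i$ as the given submanifolds, and then Lemma \ref{L:Bertini}. We obtain integral sections $s_k$ with zero divisors $\cV_k\subset\cY$.

A smooth ample divisor in a connected manifold of dimension $\geq2$ is connected. Together with Lemma \ref{L:Bertini}, this shows that $\cV_k$ is irreducible and that the $D_i\cap\cV_k$ are distinct, irreducible and generically reduced. In particular, $D_i$ cuts out a uniformizer of $\cV_k$ at the generic point of $D_i\cap\cV_k$.

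The hypersurface $V_k$ defines a quotient domain $R_k$ of $R$. The set $E_k=V_k(\R)\cap\overline{\Omega'}\subset U$ is compact and consists of smooth points. A given proper subvariety of $X$ contains $V_k$ for only finitely many $k$. By induction, it suffices to show that $E_k$ is large for infinitely many $k$.

Assume the contrary. Then for all large $k$ there is a nonzero $f_k\in R_k$ with
$$\log\|f_k\|_{E_k}<\tfrac1k\deg f_k.$$
Here $\deg f_k>0$. Otherwise $f_k$ would be an algebraic integer whose conjugates all have modulus $<1$, by Proposition \ref{P:real}(ii).

\emph{Step 3.} We construct a divisor at infinity on $\cY$ from the $f_k$. Let $r_k=\max(1,\|f_k\|_{E_k})$. On a normal model of $\cV_k$ on which $f_k$ defines a morphism to $\mathbb P^1$, consider
$$F_k=(f_k^*\infty,\ \gamma_k),\qquad\gamma_k=\log^+(|f_k|/r_k).$$
The divisor $F_k+(0,\log r_k)$ is nef. Let $a_i\geq0$ be the pole order of $f_k$ along $D_i\cap\cV_k$. Then $\log r_k\leq|a|/k$. Put
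$$Z_a=\sum a_iD_i,\qquad\theta_a=c_1(Z_a),\qquad u_k=\gamma_k-\sum a_ig_i.$$

The divisors of $F_k$ and $Z_a$ agree over the points of codimension one of $\cV_k$. The remaining components contribute nothing to the products below, by the projection formula and Lemma \ref{L:Bertini}(i). Hence, for $W=B$ and for $W=Z_a$,
\begin{equation}\label{e:lin}
F_kWL^{n-2}=(Z_aWL^{n-2}|\cV_k)+\int_{V_k}u_k\,c_1(W)\wedge\omega^{n-2}.
\end{equation}
Since $B\geq0$, it follows that
\begin{equation}\label{e:one}
\frac1k(Z_aBL^{n-2}|\cV_k)+\frac1k\int_{V_k}u_k\,c_1(B)\wedge\omega^{n-2}\geq-o(|a|).
\end{equation}

On $V_k$ we have $dd^cu_k=c_1(F_k)-\theta_a$. The positive current $c_1(F_k)$ is carried by $\{|f_k|=r_k\}$, where $u_k=-\sum a_ig_i$. Thus $u_k$ has finite energy, equal to
$$k\cD_k(u_k)=\int_{V_k}\Big(u_k\theta_a+\sum a_ig_i\,c_1(F_k)\Big)\wedge\omega^{n-2}.$$
Combining this with \eqref{e:lin} for $W=Z_a$ and with \eqref{e:int}, we obtain
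\begin{multline}\label{e:two}
\frac1k(Z_a^2L^{n-2}|\cV_k)+\frac2k\int_{V_k}u_k\theta_a\wedge\omega^{n-2}-\cD_k(u_k)\\
=\frac1k(F_kL^{n-2}|\dv Z_a)\geq-o(|a|^2).
\end{multline}
Moreover, by \eqref{e:int} applied to the section $s_k$,
\begin{equation}\label{e:restr}
\frac1k(Z_aWL^{n-2}|\cV_k)=Z_aWL^{n-1}+\int_Y\frac{\log|s_k|}k\,\theta_a\wedge c_1(W)\wedge\omega^{n-2}.
\end{equation}

Rescale $a$, $u_k$ and $\gamma_k$ so that $|a|+\|u_k\|_k=1$. By \eqref{e:two} and \eqref{e:restr}, $\cD_k(u_k)=O(|a|)$. By Theorem \ref{T:mix}(ii), along a subsequence the vectors $a$ converge and $u_k\to u$ strongly. We denote the limit vector again by $a$ and put $Z=Z_a+(0,u)$, with Green function $g$. Then $Z\geq0$. Also $Z\neq0$. Indeed, if $a=0$ then $\cD_k(u_k)\to0$ and $\|u_k\|_k\to1$, so $u$ is a nonzero locally constant function by Theorem \ref{T:mix}(i). Hence $Z\cdot L_0^n>0$. We rescale once more, by a fixed factor, so that $Z\cdot L_0^n=1$.

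\emph{Step 4.} We derive a contradiction. Since $(L_0^n|D_i)\geq(L_*^n|D_i)>0$, the normalization gives $|a|\leq C_*$ and $\int g\,\omega^n\leq C_*$. The potentials of $\omega$ are bounded uniformly in $\tau$. Hence
$$\int|u|\,\omega^n\leq C_*,\qquad|Z_a^2L^{n-1}|\leq C_*.$$

Let $\cD(u)=\int du\wedge d^cu\wedge\omega^{n-1}$. We have $T=\omega+\eta\,dd^c\psi_0\geq(1-C_*\eta)\,\omega$. Also $\cD(\psi_0)\leq C_*$, because $\psi_0$ is bounded and $\omega_{FS}$-psh. Let $\beta$ be a product of $n-1$ smooth closed $(1,1)$-forms lying between $-C_*\omega$ and $C_*\omega$. Integration by parts and the Cauchy-Schwarz inequality give
\begin{equation}\label{e:kink}
\Big|\int_Yu\,(T-\omega)\wedge\beta\Big|\leq C_*\eta\,\cD(u)^{1/2}.
\end{equation}
Let $k\to\infty$ in \eqref{e:one} and \eqref{e:two}, using \eqref{e:restr}, \eqref{e:kink} and Theorem \ref{T:mix}. We find
$$ZBL^{n-1}\geq-C_*\eta\,(1+\cD(u)),\qquad Z^2L^{n-1}\geq-C_*\eta\,(1+\cD(u)).$$
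On the other hand,
$$Z^2L^{n-1}=Z_a^2L^{n-1}+2\int u\,\theta_a\wedge\omega^{n-1}-\cD(u)\leq C_*-\cD(u).$$
So for small $\eta$ we have $\cD(u)\leq C_*$. We can then fix $\eta$, independently of $\tau$, so that $Z$ satisfies the hypotheses of Proposition \ref{P:key}.

The functions $\gamma_k$ are nonnegative and psh on $V_k\cap\Omega'$, vanish at its real points, and converge strongly to $g$ there. By \eqref{e:kink}, and since $T$ has uniformly bounded potentials, $\int g\,T\wedge\omega_*^{n-1}\leq C_*$. For small $\tau$ we have $\Omega\cap\{d<\tau\}\subset K_\tau$. Propositions \ref{P:key} and \ref{P:real}(iii) now give
$$c_*\leq\tau^{-n}\int_{K_\tau}\min(g,1)\,\omega_*^n\leq C_*(\tau/\eta)^{1/2}.$$
This is false if $\tau$ was chosen small enough, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:measure}]
Assume (ii) and let $f\neq0$. For large $j$, $f(\alpha_j)$ is a nonzero algebraic integer, so $\int\log|f|\,d\delta_{\alpha_j}\geq0$. The orbits stay in a compact set and $\log|f|$ is upper semicontinuous. This gives (i).

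Assume (i). Let $\varphi_1,\dots,\varphi_r$ be bounded continuous functions on $X(\R)$ with $\int\varphi_l\,d\mu=0$. We claim that
$$E'=\{(x,y)\in E\times\R^r:\ |y_l|\leq3e^{-\varphi_l(x)},\ 1\leq l\leq r\}$$
is large for the ring $R[y_1,\dots,y_r]$.

Let $f=\sum f_b(x)y^b\neq0$ have total degree $m$ in $y$, and choose $b$ with $|b|=m$ and $f_b\neq0$. Substitute $y_l=\frac32e^{-\varphi_l(x)}(w_l+w_l^{-1})$ with $|w_l|=1$. The coefficient of $w^b$ is $(3/2)^mf_b(x)e^{-b\cdot\varphi(x)}$. Therefore
$$\log\|f\|_{E'}\geq m\log\tfrac32+\int\big(\log|f_b|-b\cdot\varphi\big)\,d\mu\geq m\log\tfrac32.$$
The same substitution shows that cubes of side $>4$ are large. Next, $E'$ contains the product of $E$ with a fixed cube, so every coefficient satisfies $\|f_b\|_E\leq C^m\|f\|_{E'}$. Since $E$ is large,
$$\deg f\leq m+\max_b\deg f_b\leq C\log\|f\|_{E'},$$
which proves the claim.

Let $U$ be a neighborhood of $E$ in $X(\R)$. By Theorem \ref{T:Robinson} there is a totally real integral point $(\alpha,y)$, with $\alpha$ outside any given proper subvariety of $X$ and all $y_l\neq0$, whose conjugates satisfy $\alpha\in U$ and $|y_l|<4e^{-\varphi_l(\alpha)}$. The norm of $y_l$ is a nonzero integer, so
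$$\int\varphi_l\,d\delta_\alpha<\log4,\qquad1\leq l\leq r.$$
Apply this to the functions $\pm j(\phi_l-\int\phi_l\,d\mu)$, $l\leq j$, where $(\phi_l)$ is a dense sequence of compactly supported continuous functions. At the same time let $U$ shrink to $E$, and avoid the zeros of the first $j$ nonzero elements of $R$ in some enumeration. The resulting points $\alpha_j$ satisfy (ii).
\end{proof}

\begin{Remark}
In Theorem \ref{T:Robinson}, the assumption $c>0$ in \eqref{e:large} enters only through the count in Lemma \ref{L:count}. It plays the role of Robinson's condition that an interval have length greater than $4$. We do not know whether the theorem remains true with $c=0$. We have not considered splitting conditions at finite primes.
\end{Remark}

\end{document}
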